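# Rigidity of real $K$-theory and topological modular forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We decide whether the homotopy categories of modules over real $K$-theory and over topological modular forms determine their models. They do not: $ko$, $KO$, $tmf$ and $TMF$ have a continuum of exotic models, integrally and at every prime, and even the smash product fails to tell these apart. For $2$-complete real $K$-theory and for $K(2)$-local $tmf$ at $p=2$, we show that every model is a Galois twist of the standard one. Over the Witt vectors of an algebraic extension $k$ of $\mathbb F_2$, these theories are rigid exactly when $k$ has no quadratic extension.

## Introduction

The homotopy category of a stable model category is triangulated. In passing to it one forgets the mapping spectra, and the problem of rigidity asks whether they can be recovered. Schwede showed that they can for the stable homotopy category [Sch01, Sch07]. At the prime $2$, Roitzheim proved the same for $E(1)$-local spectra [Roi], and Ishak for $K(1)$-local spectra [Ish].

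A natural next question concerns the homotopy category $\mathcal D(R)$ of modules over a ring spectrum $R$. Hutschenreuter [Hut] studied it for Postnikov sections of the sphere, and obtained partial results for $ko$ at $2$. In the other direction, Franke's method [Fra] produces algebraic models when $\pi_*R$ is sparse and has small global dimension. This applies to $KO$ and $KU$ at odd primes [Pat]; see [PP] for a general theorem. Versions of the problem that include the smash product are studied in [BRW, Bar].

Franke's method does not reach $ko$ and $KO$ at $2$, or $tmf$ and $TMF$ at $2$ and $3$, because their homotopy rings have infinite global dimension. At $2$ there is no algebraic model at all, since the identity of $R/2$ has order four. To our knowledge, rigidity has remained open in all these cases. Our first result settles it.

**Non-rigidity Theorem.** *Let $R$ be one of $ko$, $KO$, $ku$, $KU$, $tmf$, $TMF$, or the localisation or completion of one of these at a prime. There is a continuum of $E_\infty$-rings $R_\alpha$ such that every $\mathcal D(R_\alpha)$ is tensor triangulated equivalent to $\mathcal D(R)$, while no two of the categories $R_\alpha\text{-mod}$ are Quillen equivalent.*

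The $R_\alpha$ are obtained by twisting $R$ with an Adams operation along the Galois group of $\mathbb F_p$, as in Morava's forms of $K$-theory [Mor]. Our second result says that in three cases nothing else can happen. For an algebraic extension $k$ of $\mathbb F_2$, write $R_k$ for the smash product of $R$ with the spherical Witt vectors of $k$.

**Rigidity Theorem.** *Let $p=2$ and let $R$ be $ko_k$, $KO_k$ or $L_{K(2)}tmf_k$. Let $\mathcal C$ be a stable model category with an equivalence of triangulated categories*
$$\Phi:\mathcal D(R)\longrightarrow \mathrm{Ho}(\mathcal C).$$
*Then $\mathcal C$ is Quillen equivalent to the modules over the twisted form $R^\chi$, for a unique continuous homomorphism*
$$\chi:\mathrm{Gal}(\overline{\mathbb F}_2/k)\longrightarrow \mathbb Z_2^\times/\{\pm1\}.$$
*All $\chi$ in a subgroup of finite index occur. In particular, $R$ is rigid if and only if $k$ has no quadratic extension.*

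The proof rests on the central idea of [Ish]: the mapping spectra of an unknown model are local because they are complete and periodic, and both properties can be read from the triangulated category. At height two we obtain the periodicity from the Hopf maps and deduce locality by the Adams–Novikov spectral sequence. Locality then lets us recover the model from its Morava $E$-homology.

Sections 1 and 2 collect background and introduce the twisted forms. Section 3 proves locality, and Section 4 shows that every model is a twisted form. Section 5 shows that $\mathcal D(R)$ depends on only finitely many layers of the higher structure of $R$. Section 6 shows that small twists leave those layers unchanged, which completes both proofs.

## 1. Stable model categories

All model categories are combinatorial, and Quillen equivalences are allowed to be zig-zags. Two such categories are Quillen equivalent exactly when their underlying $\infty$-categories are equivalent, so we work with the latter. A ring spectrum is an $E_1$-ring.

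**Definition 1.1.** A *model* for $\mathcal D(R)$ is a stable model category whose homotopy category is triangulated equivalent to $\mathcal D(R)$. It is *exotic* if it is not Quillen equivalent to $R\text{-mod}$. We call $R$ *rigid* if there is no exotic model.

A stable model category with a compact generator $X$ is Quillen equivalent to $\mathrm{End}(X)\text{-mod}$; see [SS] and [HA, 7.1.2.1]. So every model has the form $R'\text{-mod}$, with a triangulated equivalence $\Phi:\mathcal D(R)\to\mathcal D(R')$ such that $\Phi(R)=R'$.

**Lemma 1.2.** *If $R$ is an $E_\infty$-ring and $R\text{-mod}$ is Quillen equivalent to $R'\text{-mod}$, there is a map of ring spectra $R\to R'$.*

*Proof.* The ring $R'$ is the endomorphism ring of an $R$-module, hence an $R$-algebra. ∎

**Notation.** For $k\subseteq\overline{\mathbb F}_p$, let $S_k$ be the spherical Witt vectors. This is a $p$-complete $E_\infty$-ring with $\pi_*(X\wedge S_k)=\pi_*X\otimes W(k)$ for all $X$. Put $R_k=R\wedge S_k$. For $k=\overline{\mathbb F}_p$ we write $W$, $\bar S$ and $\bar R$, and $\varphi$ denotes Frobenius.

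We use Wood's equivalence $ko\wedge C\eta\simeq ku$ and its analogues from [Mat1]. At $2$ there is an equivalence of $tmf$-modules $tmf\wedge DA(1)\simeq tmf_1(3)$. Here $DA(1)$ has cells in dimensions $0,2,4,6,6,8,10,12$, and $Sq^2$ and $Sq^4$ are non-zero on its bottom class. At $3$ there is an even three-cell complex whose smash product with $tmf$ is $tmf_1(2)$.

**Definition 1.3** [HL]. A ring spectrum has *global dimension at most $d$* if every module is a retract of an iterated extension of $d+1$ free modules. A free module is a sum of suspensions of the ring.

**Lemma 1.4.** *Every ring spectrum $R$ in the two main theorems has finite global dimension.*

*Proof.* By [HL, §§1–2], a $p$-local ring $R$ has finite global dimension if, for some finite $Y$ of type $0$, the spectrum $R\wedge Y$ is an $R$-algebra whose homotopy ring has finite global dimension. Take $Y$ to be the sphere or one of the complexes above. The rings $R[1/6]$ and $R_{\mathbb Q}$ have regular homotopy.

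In the integral case, a module $N$ is the fibre of a map $N_{(2)}\vee N_{(3)}\vee N[1/6]\to N_{\mathbb Q}\vee N_{\mathbb Q}$. A free module over any of these localisations is the cofibre of a map of free $R$-modules, so the bound is again finite. ∎

## 2. Chromatic homotopy theory

Fix a prime $p$. For $K$-theory, let $n=1$ and let $\Gamma$ be the multiplicative formal group over $\mathbb F_p$. For topological modular forms, let $n=2$ and let $\Gamma$ be the formal group of a supersingular curve over $\mathbb F_p$. At $p=2$ we take the curve $y^2+y=x^3$.

Let $E$ be the Morava $E$-theory of $\Gamma$ over $\overline{\mathbb F}_p$, with maximal ideal $\mathfrak m\subset E_0$. Put
$$E^\vee_*X=\pi_*L_{K(n)}(E\wedge X),\qquad \mathbb S=\mathrm{Aut}(\Gamma_{\overline{\mathbb F}_p}),\qquad \mathbb G=\mathbb S\rtimes\hat{\mathbb Z},$$
where $\hat{\mathbb Z}$ is generated by $\varphi$. A central element $\alpha\in\mathbb Z_p^\times\subseteq\mathbb S$ acts on $E_{2i}$ by $\alpha^i$. We write $C(-,-)$ for continuous functions.

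**Theorem 2.1** ([DH], [Rog, §5.4], [Mat2, §10]).

(a) *For each closed $H\subseteq\mathbb G$ there is a $K(n)$-local $E_\infty$-ring $E^{hH}$. The $E$-algebra $L_{K(n)}(E\wedge E^{hH})$ is the $K(n)$-local colimit of the algebras $\prod_{\mathbb G/H'}E$, over the open subgroups $H'\supseteq H$.*

(b) *Every $K(n)$-local $X$ is the totalisation of $L_{K(n)}(E^{\wedge\bullet+1}\wedge X)$. If $E^\vee_*X$ is pro-free, the $s$-th term has homotopy $C(\mathbb G^s,E^\vee_*X)$.*

**Definition 2.2.** For a ring spectrum $R$, let $T(R)$ be the $\mathbb G$-set of $E_0$-algebra maps $E_0^\vee R\to\overline{\mathbb F}_p$.

This is contravariant in $R$ and depends only on $L_{K(n)}R$. We have $T(E^{hH})=\mathbb G/H$ and $T(R_k)=T(R)\times\mathrm{Hom}(k,\overline{\mathbb F}_p)$.

**Example 2.3.** We have $T(ku)=\mathbb Z_p^\times$ and $T(ko)=\mathbb Z_p^\times/\{\pm1\}$. The set $T(tmf)$ consists of the supersingular curves over $\overline{\mathbb F}_p$ equipped with an isomorphism of their formal group with $\Gamma$ [Beh].

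In each case the stabilisers in $\mathbb S$ are finite, and some power $\varphi^r$ with $r>0$ acts trivially. For $tmf$, choose $r$ so that all supersingular curves are defined over $\mathbb F_{p^r}$ with Frobenius $p^{r/2}$. All isomorphisms between their formal groups are then defined over $\mathbb F_{p^r}$.

Now let $R$ be $ko$, $ku$ or $tmf$, with $p$-completion $R_p$. An *Adams operation of index $\alpha\in\mathbb Z_p^\times$* is an $E_\infty$-automorphism of $R_p$ that acts on $\pi_{2i}R_p\otimes\mathbb Q$ by $\alpha^i$. One exists for every $\alpha$, by [GH] for $K$-theory and by [Dav, Theorems B and C] for $tmf$.

**Definition 2.4.** For an Adams operation $\psi$, the *twisted form* $R^\psi$ is the $E_\infty$-ring of homotopy fixed points of the action of $\mathbb Z$ on $\bar R$ generated by $\psi\varphi$.

Recall Lang's theorem: if $f$ is a $\varphi$-semilinear automorphism of a finitely generated $W$-module $N$, then $f-1$ is onto and $N=N^f\otimes_{\mathbb Z_p}W$. Thus $\pi_*R^\psi=(\pi_*R\otimes W)^{\psi\varphi}$, and $R^\psi$ becomes $\bar R$ after $p$-complete base change to $\bar S$.

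**Lemma 2.5.** *Let $\psi$ have index $\alpha$. Then $T(R^\psi)$ is the set $T(R)$, on which $g\in\mathbb G$ with image $\sigma\in\hat{\mathbb Z}$ now acts as $\alpha^{-\sigma}g$. If $\psi'$ has index $\alpha'$ and there is a $\mathbb G$-map $T(R^{\psi'})\to T(R^\psi)$, then $\alpha/\alpha'$ has finite order.*

*Proof.* The ring $MU_*R$ is even and $p,\dots,v_{n-1}$ is a regular sequence on it; see [Mat1] for $tmf$. So $E_0R$ is torsion-free, with completion $E_0^\vee R$. The automorphism $\alpha\wedge\psi$ of $E_0R$ is rationally the identity, hence is the identity. Therefore $\psi$ acts on $T(R)$ as $\alpha$.

Now $T(R^\psi)$ is the quotient of $T(\bar R)=T(R)\times\hat{\mathbb Z}$ by the closed group generated by $(t,\sigma)\mapsto(\alpha t,\sigma\varphi)$. This gives the first claim. By Example 2.3, $\varphi^r$ acts on $T(R^\psi)$ as $\alpha^{-r}$. So $(\alpha/\alpha')^r$ fixes the image of any $\mathbb G$-map, and lies in a finite group. ∎

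For the rest of this section let $p=2$. Let $G\subset\mathbb S$ be $\{\pm1\}$ if $n=1$, and the automorphism group $Q_8\rtimes C_3$ of the curve if $n=2$. With $\mathrm{Gal}_k=\mathrm{Gal}(\overline{\mathbb F}_2/k)$, the rings $KO_k$ and $L_{K(2)}tmf_k$ are $E^{h(G\rtimes\mathrm{Gal}_k)}$.

**Definition 2.6.** For a continuous homomorphism $\chi:\mathrm{Gal}_k\to\mathbb Z_2^\times/\{\pm1\}$, put $H_\chi=G\cdot\{\chi(\sigma)\sigma\mid\sigma\in\mathrm{Gal}_k\}$. If $R$ is $KO_k$ or $L_{K(2)}tmf_k$, put $R^\chi=E^{hH_\chi}$. Let $ko_k^\chi$ be the connective cover of $KO_k^\chi$.

**Lemma 2.7.** *Let $H\subseteq\mathbb G$ be closed, with image $\mathrm{Gal}_k$ in $\hat{\mathbb Z}$ and with $|H\cap\mathbb S|=|G|$. Then $H$ is conjugate to some $H_\chi$. The categories $R^\chi\text{-mod}$ for distinct $\chi$ are not Quillen equivalent.*

*Proof.* We first show that $H\cap\mathbb S$ is conjugate to $G$, and that the normaliser of $G$ in $\mathbb S$ is $\mathbb Z_2^\times G$. This is clear for $n=1$.

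For $n=2$, the quaternion division algebra over $\mathbb Q_2$ contains no primitive eighth root of unity. So the normal Sylow $2$-subgroup of $H\cap\mathbb S$ is a quaternion group. By Skolem–Noether it is conjugate to $Q_8$. The conjugating element can be taken in $\mathbb S$, since the uniformiser $1+i$ normalises $Q_8$. As $\mathrm{Aut}(Q_8)$ is generated by the conjugations by $G$ and $1+i$, the normaliser of $Q_8$ in $\mathbb S$ is $\mathbb Z_2^\times G$. Its torsion subgroup is $G$, which proves both claims.

It follows that $N_{\mathbb G}(G)/G=\mathbb Z_2^\times/\{\pm1\}\times\hat{\mathbb Z}$, and after conjugation $H/G$ is the graph of some $\chi$. By Lemma 1.2, a Quillen equivalence gives a $\mathbb G$-map $\mathbb G/H_\chi\to\mathbb G/H_{\chi'}$. Thus $gH_\chi g^{-1}\subseteq H_{\chi'}$ for some $g$, which must normalise $G$. Since $N_{\mathbb G}(G)/G$ is abelian, $\chi=\chi'$. ∎

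## 3. From periodicity to $K(n)$-locality

**Notation.** In this section and the next, $p=2$, spectra are $2$-local, and $M$ is the mod-$2$ Moore spectrum. We treat the following two cases together.

| $n$ | $R$ | $Y$ | $A=R\wedge Y$ | $A_*$ |
|---|---|---|---|---|
| $1$ | $KO_k$ | $C\eta$ | $KU_k$ | $W(k)[a_1^{\pm1}]$ |
| $2$ | $L_{K(2)}tmf_k$ | $DA(1)$ | $L_{K(2)}tmf_1(3)_k$ | $W(k)[a_1,a_3^{\pm1}]^\wedge_{(2,a_1)}$ |

Here $|a_i|=2i$ and $v_1\equiv a_1$ modulo $2$. We need only the following facts about $\pi_*R$; see [BR] for $n=2$. The group $\pi_0R$ is torsion-free, $2\pi_1R=0$, and $\pi_2R$ is torsion. For $n=2$, the group $\pi_3R\cong W(k)/8$ is generated by $\nu$.

Fix a triangulated equivalence $\Phi:\mathcal D(R)\to\mathcal D(R')$ with $\Phi(R)=R'$. It gives an exact functor
$$F=\Phi^{-1}(R'\wedge-):\mathrm{Ho}(\mathrm{Sp})\longrightarrow\mathcal D(R),\qquad F(S)=R.$$
The first step is Schwede's argument from [Sch01].

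**Lemma 3.1.** *We have $F(\eta)=\eta$. If $n=2$, then $F(\nu)$ is a unit multiple of $\nu$.*

*Proof.* Twice the identity of $M$ is $\mathrm{incl}\circ\eta\circ\mathrm{pinch}$. Applying both $F$ and $R\wedge-$ shows that $\delta=F(\eta)-\eta$ satisfies $\mathrm{incl}\circ\delta\circ\mathrm{pinch}=0$ on $R/2$. Hence $\mathrm{incl}\circ\delta\in2\pi_1(R/2)$. This group is zero, because $\pi_0R$ is torsion-free and so $\pi_1(R/2)=\pi_1R/2$. Thus $\delta\in2\pi_1R=0$. The second claim follows from $4F(\nu)=F(\eta)^3=4\nu$. ∎

**Lemma 3.2.** *There is an isomorphism $F(Y)\cong A$ that restricts to the unit on the bottom cell.*

*Proof.* For $n=1$ this is Lemma 3.1, so let $n=2$. For a finite spectrum $X$ with even cells, consider the representation
$$K(X)=\pi_0(E\wedge_RF(X))/\mathfrak m$$
of $G$ over $\overline{\mathbb F}_2$. The skeleta filter it, with $i$-th quotient $H_{2i}(X;\overline{\mathbb F}_2)$. On this quotient $Q_8$ acts trivially and $C_3$ acts by $\omega^i$, for a fixed non-trivial character $\omega$.

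Let $J$ be the augmentation ideal of $\overline{\mathbb F}_2[Q_8]$. The characters of $C_3$ on $J/J^2$ are $\omega^{-1}$ and $\omega^{-2}$, so $J$ is generated by eigenvectors $x$ and $y$ with these characters. We have $J^5=0$, and $J^4$ is spanned by the norm element. So some word $w$ of length four in $x,y$ is a non-zero multiple of the norm. Since the norm is $C_3$-invariant, each letter occurs twice in $w$.

Comparing characters, $x$ lowers the filtration by at least one and $y$ by at least two. Their leading terms are natural operations
$$\bar x:H_{2i}X\to H_{2i-2}X,\qquad \bar y:H_{2i}X\to H_{2i-4}X$$
that commute with double suspension. We claim that $\bar x=a\,Sq^2_*$ and $\bar y=b\,Sq^4_*$, where $a$ and $b$ are their values on $C\eta$ and $C\nu$.

To compute a matrix entry of $\bar y$, naturality lets us assume that $X$ has one $0$-cell, some $2$-cells and one $4$-cell. Its $2$-skeleton is a wedge of $S^0$ or $C\eta$ with $2$-spheres, and we may collapse the $2$-spheres. As $\pi_3S^0\to\pi_3C\eta$ is onto, the top cell is then attached by some multiple $c\nu$ on the bottom cell. The maps $X\leftarrow C(c\nu)\to C\nu$ show that the entry is $cb$, and that the corresponding entry of $Sq^4_*$ is $c$. The argument for $\bar x$ is the same without the middle cells.

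It follows that $w$ acts on $K(Y)$ from the top quotient to the bottom one, as $a^2b^2$ times a composite of Steenrod operations.

All of this also applies with $R\wedge-$ in place of $F$. In that case $K(Y)$ is the space of functions on $G/C_3$, which is the regular representation of $Q_8$, so $w$ acts non-trivially. By Lemma 3.1, passing to $F$ changes $a$ and $b$ only by non-zero factors. So for $F$ as well, the norm acts non-trivially on the eight-dimensional representation $K(Y)$. Hence $K(Y)$ is free of rank one over $\overline{\mathbb F}_2[Q_8]$, and its socle is the bottom cell.

Since $A_*$ is even, the unit of $A$ extends to a map $F(Y)\to A$. After applying $\pi_0(E\wedge_R-)/\mathfrak m$, this map is injective on the socle, hence injective, hence bijective by dimension. By Nakayama's lemma it becomes an equivalence after applying $E\wedge_R-$. That functor detects equivalences, because $A\wedge_R-\simeq Y\wedge-$ does and $E_*$ is faithfully flat over $A_*$. ∎

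Put $U=R'\wedge Y$. By Lemma 3.2 we have $\pi_*U=A_*$, and multiplication by any element of $A_*$ is induced by a self-map of the spectrum $U$.

For a $BP_*BP$-comodule $N$, write $H^s(N)=\mathrm{Ext}^s(BP_*,N)$. Recall that $H^0(N)=0$ implies $N=0$, since every element lies in a bounded below subcomodule. Let $I=(2,\dots,v_{n-1})$.

**Lemma 3.3.** *The ring $BP_*R'$ is even and commutative. The sequence $2,\dots,v_{n-1}$ is regular on $BP_*U$ and on $BP_*R'$, and $v_n$ is invertible on the quotients. Moreover $H^s(BP_*U/I)=0$ for $s>0$, while $H^0(BP_*U/I)$ is $k[a_1^{\pm1}]$ for $n=1$ and $k[a_3^{\pm1}]$ for $n=2$.*

*Proof.* Since $\pi_*U$ is even and torsion-free, so is the homotopy of the smash product of $U$ with any spectrum with even cells. Thus $BP_*U$ is even and torsion-free. Also, the canonical $BP$-resolution of $U$ is exact on homotopy groups. So $H^0(BP_*U)=A_*$ and the higher groups vanish.

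The ring $BP_*R'$ is a summand of $BP_*U=BP_*R'\otimes_{BP_*}BP_*Y$. It therefore embeds in the commutative ring $BP_*\otimes\pi_*R'\otimes\mathbb Q$.

Next, $H^*(BP_*U/2)=A_*/2=\pi_*(U\wedge M)$, concentrated in cohomological degree zero. A lift of $\eta$ to $\pi_2M$ has Hurewicz image $v_1$. Hence $v_1$ sends the class of $z\in\pi_*U$ to the Toda bracket $\langle z,\eta,2\rangle$. We may form this bracket in $\mathcal D(R')$, where its indeterminacy is $2A_*$ because $\pi_2R'$ is torsion.

By Lemma 3.1, the bracket agrees with the one formed for $A$ in $\mathcal D(R)$. So $v_1$ acts on $A_*/2$ as $a_1$. In particular, the kernel of $v_1$ on $BP_*U/2$ has no primitives and is zero. We obtain
$$H^*(BP_*U/(2,v_1))=A_*/(2,a_1),$$
again in degree zero. For $n=1$ this vanishes, so $v_1$ is invertible and we are done.

Let $n=2$. The action of $v_2$ on $H^0(BP_*U/I)=k[a_3^{\pm1}]$ commutes with self-maps of $U$. It is therefore $A_*$-linear, so it is zero or invertible. Suppose that it is zero. Then $v_2=v_1z$ for some $z\in BP_4R'/2$. Use the formula
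$$\eta_R(v_2)\equiv v_2+v_1t_1^2+v_1^2t_1\pmod 2$$
and cancel $v_1$. Modulo $I$, the coaction on $z$ is then $1\otimes z+t_1^2\otimes1$.

The comodule $BP_*C\nu$ has a basis $e_0,e_4$, and modulo $I$ the coaction on $e_4$ is $1\otimes e_4+t_1^2\otimes e_0$. There is a map $C\nu\to Y$ that is split injective on homology. It carries $ze_0+e_4$ to a non-zero primitive of degree $4$ in $BP_*U/I$. But $k[a_3^{\pm1}]$ is zero in that degree.

So $v_2$ is invertible on $H^0(BP_*U/I)$. Its kernel on $BP_*U/I$ has no primitives. Since $H^1(BP_*U/I)=0$, neither does its cokernel. Both are therefore zero. ∎

**Proposition 3.4.** *The spectrum $R'$ is $K(n)$-local.*

*Proof.* As $Y$ has type $0$, the spectrum $R'$ lies in the thick subcategory generated by $U$. So it suffices to treat $U$, which is $2$-complete because its homotopy groups are.

Ishak's criterion [Ish, Lemma 3.4] states that a $2$-complete spectrum is $K(1)$-local if and only if the Adams map $v_1^4$ acts invertibly on its mod-$2$ homotopy. For $n=1$ this holds by Lemma 3.3.

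For $n=2$, let $V_j$ be the cofibre of $v_1^{4j}$ on $M$. By the proof of Lemma 3.3,
$$\pi_*(U\wedge V_j)=A_*/(2,a_1^{4j})=H^0(BP_*(U\wedge V_j)),$$
the higher $H^s$ vanish, and $v_2$ is invertible on this comodule. For such comodules, the change of rings theorem identifies $H^*$ with the $E_2$-term of the $E(2)$-based Adams spectral sequence. That spectral sequence converges strongly to $\pi_*L_2(U\wedge V_j)$ [HS].

Thus $U\wedge V_j$ is $E(2)$-local. It is $K(2)$-local because $V_j$ has type $2$. Completeness of $A_*$ gives
$$U\wedge M\simeq\operatorname{holim}_jU\wedge V_j,\qquad U\simeq\operatorname{holim}_iU/2^i.$$
Local spectra are closed under extensions and limits, so $U$ is $K(2)$-local. ∎

## 4. The Quillen equivalence

We keep the notation of Section 3. By Lemma 3.3, the ring $E^\vee_*R'$ is even, commutative and pro-free. Write $K_*X=E_*X/\mathfrak m$ for $X=R',U,Y$. Then $K_0U=K_0R'\otimes K_0Y$.

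**Lemma 4.1.** *For some $\chi$ there is a $\mathbb G$-equivariant isomorphism of algebras $K_0R'\cong C(\mathbb G/H_\chi,\overline{\mathbb F}_2)$.*

*Proof.* Morava's change of rings theorem [Rav, Chapter 6] gives
$$H^*(\mathbb S;K_*U)\cong H^*(BP_*U/I)\otimes\overline{\mathbb F}_2.$$
Let $\mathbb P$ be the normal Sylow pro-$2$ subgroup of $\mathbb S$. Every character of $\mathbb S/\mathbb P$ occurs on exactly one $E_t/\mathfrak m$ with $0\le t<|v_n|$. So Lemma 3.3 shows that
$$H^*(\mathbb P;K_0U)=H^*(\mathbb S;K_0U)=k\otimes\overline{\mathbb F}_2, \tag{1}$$
concentrated in degree zero. These invariants are spanned by classes from $\pi_0R'$ on the bottom cell. Hence $(K_0R')^{\mathbb P}=(K_0R')^{\mathbb S}=k\otimes\overline{\mathbb F}_2$ as rings.

This ring is reduced. So the nilradical of $K_0R'$ has no $\mathbb P$-invariants, and is therefore zero. Orbits are finite, so $K_0R'$ is integral over its invariants, and thus over $\overline{\mathbb F}_2$. It follows that $K_0R'=C(T,\overline{\mathbb F}_2)$ for the profinite set $T=T(R')$, and that
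$$\mathbb P\backslash T=\mathbb S\backslash T=\mathrm{Hom}(k,\overline{\mathbb F}_2).$$
Thus $T=\mathbb G/H$, where $H$ has image $\mathrm{Gal}_k$ and $H\cap\mathbb S$ maps onto $\mathbb S/\mathbb P$.

Put $Q=H\cap\mathbb P$. Take the stalk of (1) at the orbit of the base point and apply Shapiro's lemma. This shows that $H^0(Q;K_0Y)$ is one-dimensional and $H^1(Q;K_0Y)=0$. As $Q$ is a pro-$2$ group, $K_0Y$ is then the injective hull $C(Q,\overline{\mathbb F}_2)$ of the trivial module. So $|Q|$ is the number of cells of $Y$, which is $2$ or $8$. Hence $|H\cap\mathbb S|=|G|$, and Lemma 2.7 applies. ∎

**Proposition 4.2.** *The ring spectra $R'$ and $R^\chi$ are equivalent.*

*Proof.* Let $B$ be an $E$-algebra with even and commutative homotopy, and let $\Omega$ be a finite set. An $E$-algebra map $\prod_\Omega E\to B$ amounts to a decomposition of the right module $B$ as a sum indexed by $\Omega$. Idempotents of $\pi_0B$ are central, so the mapping spectra between distinct summands vanish. The space of such maps is therefore discrete. It is the set of decompositions of $1$ into orthogonal idempotents indexed by $\Omega$.

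Apply this to $B^s=L_{K(n)}(E^{\wedge s+1}\wedge R')$. By completeness, the idempotents of $\pi_0B^s$ are those of $\pi_0B^s/\mathfrak m=C(\mathbb G^s\times T(R'),\overline{\mathbb F}_2)$. By Theorem 2.1(a), the space of ring maps $R^\chi\to B^s$ is thus the set
$$C(\mathbb G^s\times T(R'),\mathbb G/H_\chi).$$

By Proposition 3.4 and Theorem 2.1(b), we have $R'\simeq\mathrm{Tot}\,B^\bullet$. So the space of ring maps $R^\chi\to R'$ is the equaliser of the first two cofaces. This is the set of continuous $\mathbb G$-maps $T(R')\to\mathbb G/H_\chi$. Lemma 4.1 now provides a ring map that induces an isomorphism on $K_0$. It is a $K(n)$-equivalence between $K(n)$-local spectra. ∎

**Theorem 4.3.** *Let $R$ be $ko_k$, $KO_k$ or $L_{K(2)}tmf_k$. Every model for $\mathcal D(R)$ is Quillen equivalent to $R^\chi\text{-mod}$ for a unique $\chi$.*

*Proof.* Uniqueness is Lemma 2.7, and Proposition 4.2 covers the last two cases.

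Let $\Phi:\mathcal D(ko_k)\to\mathcal D(R')$ be an equivalence with $\Phi(ko_k)=R'$. The Bott class $b$ is central in $\pi_*R'$, so the localised ring spectrum $R'[b^{-1}]$ exists [HA, §7.2.3]. Restricting $\Phi$ to the modules on whose homotopy $b$ is invertible gives an equivalence $\mathcal D(KO_k)\simeq\mathcal D(R'[b^{-1}])$, taking one ring to the other. So $R'[b^{-1}]\simeq KO_k^\chi$, and $R'$ is its connective cover. ∎

## 5. From congruences to triangulated equivalences

A triangulated category of finite dimension should see only finitely many higher operations. This principle underlies [Pst, PP, Bar] and the algebraic examples of [RSV]. We need a version that assumes finite global dimension of $R$ rather than of $\pi_*R$. The prime $p$ is again arbitrary.

**Notation.** A filtered spectrum $X$ is a tower $\cdots\to X^{w+1}\to X^w\to\cdots$, with colimit $|X|$. Put $X(j)^w=X^{w+j}$, and let $\tau:X(1)\to X$ be the structure map.

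We use the Day convolution and the $t$-structure in which $X$ is connective when each $X^w$ is $w$-connective. Its heart consists of graded abelian groups, and $\pi_i^\heartsuit X=(\pi_{w+i}X^w)_w$.

For an $E_\infty$-ring $R$, the Whitehead tower $\tilde R=(\tau_{\ge w}R)_w$ is a connective $E_\infty$-algebra with $\pi_0^\heartsuit\tilde R=\pi_*R$. For $i\geq0$, the map $\tau^i$ identifies $\pi_i^\heartsuit\tilde R$ with $\pi_{*+i}R$. Let $P_mR$ be the $m$-truncation of $\tilde R$, so that $(P_mR)^w=\tau_{[w,w+m]}R$.

**Definition 5.1.** Two $E_\infty$-rings $R$ and $R'$ are *$m$-congruent* if $P_mR\simeq P_mR'$ as filtered $E_\infty$-algebras.

**Remark 5.2.** Congruence is preserved by smashing with $S_k$ and by inverting corresponding homotopy classes. When $\pi_*R$ is Noetherian, it is also preserved by completing at corresponding ideals. Indeed, each construction can be performed on filtered algebras. It is exact on the finitely generated modules $\pi_i^\heartsuit P_mR$, and so commutes with $P_m$.

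A *cell of degree $s$* over a filtered algebra $B$ is a sum of modules $\Sigma^aB(b)$ with $a+b=s$. A module has *amplitude $[0,N]$* if it is a finite iterated extension of cells with degrees in that interval.

**Lemma 5.3.**

(a) *If $X$ and $Z$ are $\tilde R$-modules of amplitude $[0,N]$ and $j\ge N$, then $[X(j),Z]\to[|X|,|Z|]$ is bijective.*

(b) *Base change along $\tilde R\to P_mR$ is an equivalence between the homotopy categories of modules of amplitude $[0,m]$.*

*Proof.* (a) The cofibre of the map from $\tilde R$ to the constant tower on $R$ is $(-1)$-truncated. So the cofibre of the map from $Z$ to the constant tower on $|Z|$ is $(N-1)$-truncated. As $X(j)$ is $N$-connective, the claim follows.

(b) Let $X$ and $Z$ have amplitude $[0,m]$. The fibre of $Z\to P_mR\wedge_{\tilde R}Z$ is $(m+1)$-connective, so the spectrum of maps from $X$ to this fibre is $1$-connective. Base change is therefore bijective on $[X,Z]$ and on $[X,\Sigma Z]$. The first statement gives full faithfulness. The second lets us lift extensions of cells inductively. ∎

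**Proposition 5.4.** *Suppose that $R$ has global dimension at most $d$ and is $(12d+3)$-congruent to $R'$. Then $\mathcal D(R)$ and $\mathcal D(R')$ are tensor triangulated equivalent.*

*Proof.* Put $N=4d+1$. Lemma 5.3(b) gives an equivalence $\Psi$ between the homotopy categories of modules of amplitude $[0,3N]$ over $\tilde R$ and over $\tilde R'$. It comes from base change, so within this range it respects amplitudes, shifts, $\tau$, cofibre sequences and smash products.

For $e\le N$, let $\mathcal T_e$ have as objects the $\tilde R$-modules of amplitude $[0,e]$, and as morphisms the maps between their colimits in $\mathcal D(R)$. Define $\Phi:\mathcal T_N\to\mathcal D(R')$ by
$$\Phi(X)=|\Psi X|,\qquad \Phi(|f|)=|\Psi f|\quad\text{for } f:X(j)\to Z,\ 0\le j\le2N.$$
By Lemma 5.3(a) this is well defined and bijective on morphisms. It is a functor, because the composite of maps represented with $j=N$ is represented with $j=2N$. It commutes with suspension, which is represented by $X\mapsto\Sigma X(-1)$.

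By Lemma 5.3(a) and induction, an iterated extension of $d+1$ free $R$-modules is the colimit of an object of $\mathcal T_d$. So every $R$-module is a retract of such a colimit. Since idempotents split in $\mathcal D(R')$, the functor $\Phi$ extends to a fully faithful additive functor on $\mathcal D(R)$.

A morphism of $\mathcal T_d$ is represented by a map $X(d)\to Z$, whose cofibre has amplitude $[0,2d+1]$. So $\Phi$ preserves its exact triangle. Every exact triangle of $\mathcal D(R)$ is a direct summand of one of these, and hence $\Phi$ is exact.

For $X,Z\in\mathcal T_{2d}$, the functor $\Psi$ gives a natural isomorphism $\Phi(X\wedge Z)\cong\Phi X\wedge\Phi Z$. It extends uniquely to retracts. The unit, symmetry and associativity diagrams commute on $\mathcal T_d$, and so everywhere.

Finally, $\Phi(R)=R'$, so $\Phi$ preserves homotopy groups and therefore coproducts. Its essential image is a localising subcategory containing $R'$, which is all of $\mathcal D(R')$. ∎

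## 6. The exotic models

Let $R$ be $ko$, $ku$ or $tmf$, and put $\Lambda=\pi_*R$. This is a finitely generated ring; see [BR] for $tmf$. Each $\Lambda_i$ is a finitely generated group, and $\Lambda\otimes\mathbb Q$ is polynomial on even generators.

**Lemma 6.1.** *If $R'$ is a rational $E_\infty$-ring, an $E_\infty$-map $P_jR\to P_jR'$ is determined up to homotopy by its effect on $\pi_0^\heartsuit$.*

*Proof.* Such a map is the same as a map out of $\tilde R\otimes\mathbb Q$, which is the free rational $E_\infty$-algebra on a cell of degree zero. ∎

For $j\ge1$, let $L_j$ be the $E_\infty$-cotangent complex of $P_{j-1}R$, and put
$$U_j=[L_j,\Sigma^j\Lambda_{*+j}],\qquad V_j=[L_j,\Sigma^{j+1}\Lambda_{*+j}].$$
By [HA, 7.4.1.26 and 7.4.1.28], $P_jR\to P_{j-1}R$ is a square-zero extension, and such extensions and their automorphisms are classified by derivations. Let $\kappa_j\in V_j$ be its class.

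**Lemma 6.2.** *The group $V_j$ is finitely generated and $U_j$ is finite. Their formation commutes with tensoring the coefficients with $W$, $\mathbb Q$ or $W[1/p]$.*

*Proof.* Call a connective filtered algebra $B$ *Noetherian* if $\pi_0^\heartsuit B$ is Noetherian and each $\pi_i^\heartsuit B$ is finitely generated over it. Call a bounded below $B$-module *coherent* if each $\pi_i^\heartsuit$ is finitely generated. A coherent module over a Noetherian algebra has a cell structure with finitely many generators in each degree. In particular, coherent modules are closed under smash products over $B$.

The filtered sphere is Noetherian, so the smash square of $\mathbb Z$ is coherent over it. Thus $\Lambda\wedge\Lambda$ is built from increasingly connective shifts of $\Lambda\otimes^L N\otimes^L\Lambda$, with $N$ a finitely generated group. Their homotopy groups are finitely generated over $\Lambda\otimes\Lambda$. It follows that $B\wedge B$ is Noetherian for $B=P_{j-1}R$.

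By induction, the algebras $S^s\otimes B=B\wedge_{S^{s-1}\otimes B}B$ are Noetherian and coherent over $B$ for $s\ge1$. By [HA, 7.4.3.12], the natural map from the cofibre of $B\to S^s\otimes B$ to $\Sigma^sL_j$ has $2s$-connective fibre. Letting $s$ grow shows that $L_j$ is coherent. This gives finite generation and the statement on coefficients.

Rationally, the cotangent complex of $\tilde R$ is a cell of degree zero. The relative cotangent complex of $\tilde R\to B$ is $(j+1)$-connective. Neither has non-zero maps to $\Sigma^j\Lambda_{*+j}\otimes\mathbb Q$, so $U_j\otimes\mathbb Q=0$. ∎

For $\mu\in W^\times$, let $d_\mu$ be the ring automorphism of $\Lambda\otimes W$ that multiplies degree $i$ by $\mu^i$.

**Proposition 6.3.** *For each $m$ there is an $N\ge1$ with the following property. Let $\beta\in\mathbb Z_p^\times$, let $\psi$ be an Adams operation of index $\beta^2$, and choose $\mu\in W^\times$ with $\varphi(\mu)=\beta^{-1}\mu$. Then there is an equivalence $P_mR_p\simeq P_mR^{\psi^N}$ that induces $d_\mu^N$.*

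*Proof.* Let $\Gamma_j$ be the group of homotopy classes of automorphisms of $P_j\bar R$ as a filtered $E_\infty$-algebra over $\bar S$. Frobenius acts on it by $g^\varphi=\varphi g\varphi^{-1}$, fixing $\psi$. We construct an integer $N_j$, independent of $\beta$, $\psi$ and $\mu$, and an element $g\in\Gamma_j$ inducing $d_\mu^{N_j}$, such that
$$g\theta=\theta g,\qquad g^\varphi=\theta^{-1}g,\qquad\text{where }\theta=\psi^{N_j}. \tag{2}$$
These relations persist when $g$ and $\theta$ are raised to a common power.

Let $j=0$. The automorphism $\psi d_\beta^{-1}$ of $\Lambda\otimes\mathbb Z_p$ is the identity modulo torsion. Such automorphisms form a finite group, since $\Lambda$ is finitely generated. Let $N_0$ be its order. Then $\psi^{N_0}=d_\beta^{N_0}$, and $g=d_\mu^{N_0}$ satisfies (2).

Now suppose that $g,\theta\in\Gamma_{j-1}$ are given. By Lemma 6.2, the derivation groups for $P_{j-1}\bar R$ are $U_j\otimes W$ and $V_j\otimes W$. The group $\Gamma_{j-1}$ acts on them $W$-linearly and compatibly with $\varphi$. The effect of an automorphism on $\pi_j^\heartsuit$ is determined through $\tau^j$ by its effect on $\pi_0^\heartsuit$. So the classification of square-zero extensions gives two facts:

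- An element of $\Gamma_{j-1}$ lifts to $\Gamma_j$ if and only if it fixes $\kappa_j$.
- The kernel $K$ of $\Gamma_j\to\Gamma_{j-1}$ is an equivariant quotient of $U_j\otimes W$.

After inverting $p$, Lemma 6.1 shows that $g$ comes from the automorphism of $\bar R[1/p]$ that rescales the free generators. So $g\kappa_j-\kappa_j$ is torsion. Put
$$Z=U_j\oplus(\mathbb Z\kappa_j+\mathrm{tors}\,V_j).$$
Then $g$ and $\theta$ act on $Z\otimes W$ by automorphisms that are the identity modulo torsion. Among all such $W$-linear automorphisms, those commuting with $\varphi$ are defined on $Z\otimes\mathbb Z_p$. They form a finite group, say of order $e$.

Thus $\theta^e$ acts trivially on $Z\otimes W$. By (2), the action of $g^e$ then commutes with $\varphi$, so $g^{e^2}$ acts trivially too. Replace $g$ and $\theta$ by their $e^2$-th powers.

Now $g$ lifts to some $h\in\Gamma_j$, and $\theta$ lifts as a power of $\psi$. The subgroup generated by $K$, $h$ and $\theta$ is a central extension of an abelian group by $K$. Moreover, $K$ is killed by $f=|U_j|$. On such a group, $z\mapsto z^{2f}$ is a homomorphism that kills $K$ and has central image. Since $h^\varphi\in\theta^{-1}hK$, the pair $(h^{2f},\theta^{2f})$ satisfies (2). This completes the induction, with $N_j=2fe^2N_{j-1}$.

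Take $N=N_m$. The second relation in (2) says that $g\varphi g^{-1}=\theta\varphi$. Hence $g$ induces an equivalence between the homotopy fixed points of $\varphi$ and of $\theta\varphi$ on $P_m\bar R$. By Lang's theorem, $\varphi-1$ and $\theta\varphi-1$ are onto on homotopy groups. So these fixed points are $P_mR_p$ and $P_mR^\theta$. ∎

**Corollary 6.4.** *In this situation, $R^{\psi^N}$ is the $p$-completion of an $E_\infty$-ring that is $m$-congruent to $R$.*

*Proof.* Put $\theta=\psi^N$. Since $R_{\mathbb Q}$ is free, there is an $E_\infty$-map $R[1/p]\to R^\theta[1/p]$ inducing $d_\mu^N$. Let $R'$ be the pullback of
$$R[1/p]\longrightarrow R^\theta[1/p]\longleftarrow R^\theta.$$
On homotopy groups, this diagram is isomorphic to $R[1/p]\to R_p[1/p]\leftarrow R_p$, whose pullback is $R$. Both Mayer–Vietoris sequences are short exact, so $P_m$ preserves both pullbacks. After applying $P_m$, the two diagrams are equivalent by Proposition 6.3 and Lemma 6.1. ∎

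We can now prove the main theorems. Every ring spectrum in them arises from $ko$, $ku$ or $tmf$ by the constructions of Remark 5.2. For instance, $TMF=tmf[\Delta^{-24}]$, and $L_{K(2)}tmf_k$ is the completion of $tmf_k[\Delta^{-24}]$ at $(2,c_4)$.

The localisations and completions used here do not change the $K(n)$-localisation. The same holds for the twisted forms, because over $\bar S$ the corresponding classes differ from the original ones only by units of $W$.

*Proof of the Non-rigidity Theorem.* Let $p$ be the given prime, or any prime in the integral case. By Lemma 1.4, the given ring has finite global dimension $d$. Apply Proposition 6.3 to $ko$, $ku$ or $tmf$ with $m=12d+3$. The indices $\alpha=\beta^{2N}$ fill an open subgroup of $\mathbb Z_p^\times$, and we pass to a torsion-free open subgroup of it.

For each such $\alpha$, Corollary 6.4 and Remark 5.2 give an $E_\infty$-ring $R_\alpha$ that is $m$-congruent to the given ring. Proposition 5.4 provides the tensor triangulated equivalence.

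If $R_\alpha\text{-mod}$ and $R_{\alpha'}\text{-mod}$ are Quillen equivalent, Lemma 1.2 gives a $\mathbb G$-map $T(R_{\alpha'})\to T(R_\alpha)$. Then $\alpha=\alpha'$ by Lemma 2.5. ∎

*Proof of the Rigidity Theorem.* The first assertion is Theorem 4.3. The construction just given, with a smash product with $S_k$ included, yields a model $R_\alpha\text{-mod}$ for every $\alpha$ in an open subgroup of $\mathbb Z_2^\times$. By Lemma 2.5, we have $T(R_\alpha)=\mathbb G/H_\chi$ with $\chi(\sigma)=\alpha^\sigma$. These characters form a subgroup of finite index in $\mathrm{Hom}(\mathrm{Gal}_k,\mathbb Z_2^\times/\{\pm1\})$.

Finally, $\mathbb Z_2^\times/\{\pm1\}\cong\mathbb Z_2$, and $\mathrm{Gal}_k$ is a closed subgroup of $\hat{\mathbb Z}$. So the group of characters is zero if $k$ has no quadratic extension, and is isomorphic to $\mathbb Z_2$ otherwise. ∎

We have not determined whether every $\chi$ occurs, since our bounds are far from sharp. Nor have we classified the models for $tmf$ itself. There it would be interesting to know whether regluing its $K(1)$-local and $K(2)$-local parts gives exotic models that persist over $\overline{\mathbb F}_p$.
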